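\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[A short proof of $\ell^p$ decoupling]
{A short proof of $\ell^p$ decoupling\\ for paraboloids of every signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh proved that the restriction conjecture for the (hyperbolic) paraboloid in
$\R^d$ implies the sharp $\ell^p$ decoupling theorem for the (hyperbolic)
paraboloid in $\R^{2d-1}$. We give a short, self-contained proof which does
not need the hypothesis and works in every dimension. Apart from parabolic
rescaling, it uses only H\"older's inequality, Plancherel's theorem, and a
count of the tubes passing through two points.
\end{abstract}

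\maketitle

\section{Introduction}

Fix $n\ge1$, $K\ge1$, and a form $Q(\xi)=\pm\xi_1^2\pm\dots\pm\xi_n^2$ with
any choice of signs. Let
\[
2\le p\le 2+\frac4n,\qquad \kappa=n\Big(\frac12-\frac1p\Big).
\]
The letters $N$ and $r$ denote powers of $2$, and $\cP_N$ is the set of closed
dyadic cubes of side $1/N$ in $[0,1]^n$. An \emph{$N$-family} is a collection
of functions $F_\theta\in L^p(\R^{n+1})$, $\theta\in\cP_N$, with
\[
\operatorname{supp}\widehat{F_\theta}\subset
\{(\xi,\omega):\ \xi\in\theta,\ |\omega-Q(\xi)|\le KN^{-2}\}.
\]

\begin{theorem}\label{main}
For every $\e>0$ there is $A=A(n,p,K,\e)$ such that every $N$-family satisfies
\[
\Big\|\sum_\theta F_\theta\Big\|_p\le
A\,N^{\kappa+\e}\Big(\sum_\theta\|F_\theta\|_p^p\Big)^{1/p}.
\]
\end{theorem}

\subsection*{Previous proofs}
This inequality is due to Bourgain and Demeter \cite{BD15,BD17}. Their proof
uses the multilinear theory of Bennett, Carbery and Tao \cite{BCT}, the
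broad--narrow decomposition of Bourgain and Guth \cite{BG}, and decoupling in
lower dimensions. There are other proofs for the parabola, such as
\cite{GMW,CDW}, and for the hyperbolic paraboloid in $\R^3$ \cite{DW}.

Oh \cite[Theorem 1.3]{Oh} showed that the restriction conjecture in $\R^d$
implies the case $n=2d-2$. He first quotes a result from \cite{GMO} which
converts the restriction conjecture into a small cap decoupling inequality.
He then lifts that inequality to cylinders and applies it alternately in two
groups of variables, along a sequence of non-cubical boxes. With the planar
restriction theorem, this gives a short proof for $n=2$. For $n=4,6,\dots$
the input is the full restriction conjecture in dimension $3,4,\dots$.

\subsection*{What is new}
We prove Theorem \ref{main} from scratch. This gives Oh's theorem with its
hypothesis removed, and for odd $n$ as well. The proof uses no restriction
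estimate, small caps, cylindrical decoupling, multilinear estimate,
interpolation theorem or pigeonholing. All caps lie over dyadic cubes, and all
dimensions, signatures and exponents are treated at once.

Given an $N$-family, put $F=\sum_\theta F_\theta$. For $r\le N$ and
$\tau\in\cP_r$, put $F_\tau=\sum_{\theta\subset\tau}F_\theta$, and define
\[
G_r=\Big(\sum_{\tau\in\cP_r}|F_\tau|^2\Big)^{1/2},\qquad
S(r)=\|G_r\|_p,\qquad
D(r)=r^\kappa\Big(\sum_{\tau\in\cP_r}\|F_\tau\|_p^p\Big)^{1/p}.
\]
H\"older's inequality, applied pointwise to the $r^n$ terms, gives
\begin{equation}\label{trivial}
\|F\|_p\le r^{n/2}S(r),\qquad S(r)\le D(r).
\end{equation}
The whole proof rests on one further inequality,
\begin{equation}\label{key}
S(r)^2\lesssim(\log r)\,D(r)\,S(r^2).
\end{equation}

Passing from scale $r$ to scale $r^2$ by a tube estimate and $L^2$
orthogonality, and then iterating, is the scheme of \cite{BD15}, in the
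``ball inflation'' form of \cite{BDG}. Our tube estimate, Lemma \ref{tubes},
is a discrete form of the classical X-ray inequality of Drury and Christ
\cite{Dr,Ch}, and we prove it directly. The point that appears to be new is
that this elementary \emph{linear} estimate gives \eqref{key}, and so
suffices for $\ell^p$ decoupling in the full range of $p$. We do not claim the
stronger $\ell^2$ decoupling of \cite{BD15}, which fails for indefinite $Q$.

The case $p=2$ is Plancherel's theorem, so assume $p>2$. Constants implied by
$\lesssim$ and $O(\cdot)$ depend only on $n,p,K$. Points of $\R^n\times\R$
are written $z=(x,t)$.

\section{Tubes through two points}

Let $r\ge2$ and let $I$ be an interval of length $r^2$. For
$\tau=c_\tau+[0,1/r]^n\in\cP_r$, put $v_\tau=\nabla Q(c_\tau)$. Let $\T_\tau$
be the partition of $\R^n\times I$ into the tubes
\[
\{(x,t):\ t\in I,\ x+tv_\tau\in r(a+[0,1)^n)\},\qquad a\in\Z^n.
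\]
Each tube has volume $V=r^{n+2}$. Put $\T=\bigcup_\tau\T_\tau$.

\begin{lemma}\label{tubes}
For all nonnegative numbers $b=(b_T)_{T\in\T}$,
\[
\Big\|\sum_T b_T^2\,1_T\Big\|_{p/2}\lesssim
(V\log r)^{2/p}\,\|b\|_{\ell^2}\|b\|_{\ell^p}.
\]
\end{lemma}

\begin{proof}
Write $\Lambda=(V\log r)^{2/p}$ and $\rho(t)=r^{-1}+r^{-2}|t|$. If $z$ and
$z'$ lie in the same tube of $\T_\tau$, then
$|x-x'+(t-t')v_\tau|_\infty\le r$ and $|t-t'|\le r^2$. The $r^n$ vectors
$v_\tau$ are $1/r$-separated, so
\begin{equation}\label{two}
\#\{T\in\T:\ z,z'\in T\}\lesssim
\min\Big(r,\frac{r^2}{|t-t'|}\Big)^n\lesssim\rho(t-t')^{-n}.
\end{equation}

Let $q=p/(p-2)$ be the exponent dual to $p/2$. Take $f\ge0$ with
$\|f\|_q=1$, and put $m_T=\int_Tf$. Cut each $T$ by a hyperplane $t=t_T$
into two parts $T^-$ and $T^+$, on each of which $f$ has integral $m_T/2$.
By H\"older's inequality,
\[
\frac{m_T}2\le
\Big(\int_{T^\pm}f^q\,\rho(t-t_T)^{n/2}\,dz\Big)^{1/q}
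\Big(\int_T\rho(t-t_T)^{-n(p-2)/4}\,dz\Big)^{2/p}.
\]
The last factor is $O(\Lambda)$ because $n(p-2)/4\le1$. This is the only use
of the upper bound on $p$.

Multiply the inequalities for $T^-$ and $T^+$, and take $q$th powers. If
$t\le t_T\le t'$, then $\rho(t-t_T)$ and $\rho(t'-t_T)$ are both at most
$\rho(t-t')$. Hence
\[
m_T^{2q}\lesssim\Lambda^{2q}
\int_T\int_T f(z)^qf(z')^q\rho(t-t')^n\,dz\,dz'.
\]
Summing over $T$ and using \eqref{two} gives
$\|m\|_{\ell^{2q}}\lesssim\Lambda$. Since $\frac12+\frac1p+\frac1{2q}=1$,
\[
\int f\sum_Tb_T^21_T=\sum_Tb_T\cdot b_T\cdot m_T
\lesssim\Lambda\,\|b\|_{\ell^2}\|b\|_{\ell^p}.
\]
Take the supremum over $f$.
\end{proof}

\section{From scale $r$ to scale $r^2$}

We recall the Plancherel--P\'olya sampling inequality. If $u\in\{2,p\}$ and
$h\in L^u(\R^{n+1})$ has Fourier support in a ball of radius $O(1)$, then
\begin{equation}\label{sample}
\sum_U\sup_U|h|^u\lesssim\|h\|_u^u,
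\end{equation}
where $U$ runs over the unit lattice cubes. Indeed, after a modulation,
$h=h*\phi$ for a fixed Schwartz function $\phi$. Thus
$|h|^u\lesssim|h|^u*|\phi|$, and $\sum_U\sup_{z\in U}|\phi(z-z')|\lesssim1$
uniformly in $z'$.

\begin{lemma}\label{step}
Inequality \eqref{key} holds for every $N$-family whenever $4\le r^2\le N$.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]^{n+1}$ and with
Fourier support in the unit ball. For each cube $B=r^2(k+[0,1)^{n+1})$,
$k\in\Z^{n+1}$, put $\psi_B(z)=\psi(r^{-2}z-k)$ and
\[
X_B=r^{\kappa p}\int|\psi_B|^2\sum_{\tau\in\cP_r}|F_\tau|^p,\qquad
Y_B=\int|\psi_B|^2\,G_{r^2}^p.
\]
Since $\sum_B|\psi_B|^2\lesssim1$, we have
\begin{equation}\label{sums}
\sum_BX_B\lesssim D(r)^p,\qquad \sum_BY_B\lesssim S(r^2)^p.
\end{equation}

Fix $B$, and form the tubes of Section 2 with $I$ the projection of $B$ to
the $t$-axis. For $T\in\T_\tau$ put $b_T=\sup_T|\psi_BF_\tau|$, so that
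\begin{equation}\label{major}
G_r^2\le\sum_Tb_T^21_T\quad\text{on }B.
\end{equation}
We have $Q(\xi)-v_\tau\cdot\xi=Q(\xi-c_\tau)-Q(c_\tau)$, and multiplication
by $\psi_B$ moves frequencies by at most $r^{-2}$. So on the Fourier support
of $\psi_BF_\tau$,
\[
\xi=c_\tau+O(r^{-1}),\qquad \omega-v_\tau\cdot\xi=-Q(c_\tau)+O(r^{-2}).
\]
The substitution $(x,t)=(ry-r^2sv_\tau,\,r^2s)$ sends the frequency
$(\xi,\omega)$ to $(r\xi,\,r^2(\omega-v_\tau\cdot\xi))$, and therefore puts
this support in a ball of radius $O(1)$. It has Jacobian $V$ and turns the
tubes of $\T_\tau$ into unit lattice cubes. Applying \eqref{sample} and
summing over $\tau$ gives
\[
V\|b\|_{\ell^u}^u\lesssim\sum_{\tau\in\cP_r}\|\psi_BF_\tau\|_u^u,
\qquad u\in\{2,p\}.
\]

For $u=p$, the right side is $\lesssim r^{-\kappa p}X_B$. For $u=2$, note that
the functions $\psi_BF_\sigma$, $\sigma\in\cP_{r^2}$, have boundedly
overlapping Fourier supports, and that
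$\int|\psi_B|^2\lesssim|B|=r^nV$. By Plancherel and H\"older,
\[
\sum_{\tau\in\cP_r}\|\psi_BF_\tau\|_2^2\lesssim
\int|\psi_B|^2G_{r^2}^2\lesssim(r^nV)^{1-2/p}\,Y_B^{2/p}.
\]
We have shown that
\[
\|b\|_{\ell^p}\lesssim r^{-\kappa}(X_B/V)^{1/p},\qquad
\|b\|_{\ell^2}\lesssim r^{\kappa}(Y_B/V)^{1/p}.
\]
Now \eqref{major} and Lemma \ref{tubes} give
\[
\int_BG_r^p\lesssim(\log r)\,(X_BY_B)^{1/2}.
\]
Sum over $B$, using Cauchy--Schwarz and \eqref{sums}, and raise to the
power $2/p$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection*{Iteration}
Let $r_j=2^{2^j}$, so that $r_0=2$ and $r_{j+1}=r_j^2$. Suppose $r_J\le N$.
By Lemma \ref{step}, there is $C_0=C_0(n,p,K)\ge1$ with
\[
S(r_j)\le\big(C_02^jD(r_j)\big)^{1/2}S(r_{j+1})^{1/2},\qquad 0\le j<J.
\]
Chain these inequalities and use \eqref{trivial} at both ends. Since
$\prod_{j\ge0}(C_02^j)^{2^{-j-1}}=2C_0$, we obtain
\begin{equation}\label{mean}
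\|F\|_p\le C_1\,D(r_J)^{2^{-J}}\prod_{j=0}^{J-1}D(r_j)^{2^{-j-1}},
\end{equation}
where $C_1=2^{n/2+1}C_0$ does not depend on $J$.

\subsection*{Parabolic rescaling}
The change of frequency variables
\begin{equation}\label{rescale}
\xi=c+\lambda\xi',\qquad
\omega=Q(c)+\lambda\nabla Q(c)\cdot\xi'+\lambda^2\omega'
\end{equation}
satisfies $\omega-Q(\xi)=\lambda^2(\omega'-Q(\xi'))$. In physical space it is
a modulation and a linear change of variables, so it multiplies the $L^p$
norm of every function by the same factor. For $\tau\in\cP_r$, the choice
$c=c_\tau$, $\lambda=1/r$ turns $(F_\theta)_{\theta\subset\tau}$ into an
$(N/r)$-family with the same $K$.

\subsection*{Induction}
Given $\e>0$, choose $J$ with $2^{\e J/2}\ge C_1$, and put $A=r_J^{n/2}$. We
show by induction on $N$ that every $N$-family satisfies
\[
\|F\|_p\le AN^\e D(N),
\]
which is the theorem. For $N\le r_J$, this follows from \eqref{trivial} with
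$r=N$.

Let $N>r_J$. Apply the induction hypothesis to each rescaled $F_\tau$,
$\tau\in\cP_{r_j}$, and sum the $p$th powers. This gives
\[
D(r_j)\le r_j^{-\e}\,AN^\e D(N),\qquad 0\le j\le J.
\]
Insert these bounds in \eqref{mean}. The exponents there add up to $1$, and
$r_j^{2^{-j-1}}=2^{1/2}$ for every $j$. Hence
\[
\|F\|_p\le C_12^{-\e J/2}\,AN^\e D(N)\le AN^\e D(N).
\]
This proves Theorem \ref{main}. \qed

\subsection*{Oh's formulation}
In \cite{Oh}, $R\ge1$ is any real number, $\widehat F$ is supported in the
$R^{-1}$-neighborhood of the graph of $Q$ over $[0,1]^n$, and the $F_\theta$
are the Fourier projections of $F$ over the cubes of the grid $R^{-1/2}\Z^n$.
We may assume that all $F_\theta$ lie in $L^p$. On that neighborhood,
$\xi\in[-1,2]^n$ and $|\omega-Q(\xi)|\le5n/R$.

Enclose $[-1,2]^n$ in a cube made of $N^n$ grid cubes, where $N$ is a power of
$2$ comparable to $R^{1/2}$. Then \eqref{rescale}, with $c$ the lowest corner
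of this cube and $\lambda=NR^{-1/2}$, turns $(F_\theta)$ into an $N$-family
with $K=5n$. Theorem \ref{main} gives
\[
\|F\|_p\le C_{n,p,\e}\,R^{\frac n2(\frac12-\frac1p)+\e}
\Big(\sum_\theta\|F_\theta\|_p^p\Big)^{1/p},\qquad 2\le p\le2+\frac4n.
\]
For $n=2d-2$ this is exactly the conclusion of \cite[Theorem 1.3]{Oh}, for
every $d\ge2$ and every choice of signs.

\begin{thebibliography}{99}

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao,
\emph{On the multilinear restriction and Kakeya conjectures},
Acta Math. 196 (2006), 261--302.

\bibitem{BD15} J. Bourgain and C. Demeter,
\emph{The proof of the $\ell^2$ decoupling conjecture},
Ann. of Math. 182 (2015), 351--389.

\bibitem{BD17} J. Bourgain and C. Demeter,
\emph{Decouplings for curves and hypersurfaces with nonzero Gaussian
curvature}, J. Anal. Math. 133 (2017), 279--311.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth,
\emph{Proof of the main conjecture in Vinogradov's mean value theorem for
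degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

\bibitem{BG} J. Bourgain and L. Guth,
\emph{Bounds on oscillatory integral operators based on multilinear
estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{Ch} M. Christ,
\emph{Estimates for the $k$-plane transform},
Indiana Univ. Math. J. 33 (1984), 891--910.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu,
\emph{Diameter-free reverse inequalities and superorthogonality},
arXiv:2609.13105.

\bibitem{DW} C. Demeter and S. Wu,
\emph{Restriction and decoupling estimates for the hyperbolic paraboloid in
$\R^3$}, preprint, 2025.

\bibitem{Dr} S. W. Drury,
\emph{$L^p$ estimates for the X-ray transform},
Illinois J. Math. 27 (1983), 125--129.

\bibitem{GMO} L. Guth, D. Maldague and C. Oh,
\emph{Small cap decoupling for the paraboloid in $\R^n$},
arXiv:2307.06445.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang,
\emph{Improved decoupling for the parabola},
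J. Eur. Math. Soc. 26 (2024), 875--917.

\bibitem{Oh} C. Oh,
\emph{On decoupling and restriction estimates},
arXiv:2503.14276.

\end{thebibliography}

\end{document}
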